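\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\SL}{{\rm SL}(2,\R)}
\newcommand{\SO}{{\rm SO}(2)}
\newcommand{\DC}{{\rm DC}_d(\gamma,\tau)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Optimal decay of the gap length]{Optimal decay of the gap length for $C^k$ quasi-periodic Schr\"odinger operators and the sharp regularity threshold}
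\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quasi-periodic Schr\"odinger operators with a Diophantine frequency of exponent $\tau$ and a small $C^k$ potential $V$. For every $k>2\tau$ we prove that the gap with label $m$ has length at most $C\|V\|_k|m|^{-k}$, and that the spectrum is homogeneous and purely absolutely continuous. The exponent $k$ is optimal, and so is the threshold $2\tau$: the gap estimate can fail for each $1<k<2\tau$, and homogeneity can fail for each $k<2\tau$. For $k\le1$ the gap estimate needs neither smallness nor a Diophantine condition. For almost every frequency, these results determine all $k$ for which the gap estimate holds, and all $k$ for which homogeneity holds.
\end{abstract}

\maketitle

\section{Introduction}
Let $V:\T^d=\R^d/\Z^d\to\R$ be continuous, and let $\alpha\in\R^d$ be such that $(1,\alpha)$ is rationally independent. The operators
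\[
(H_{V,\alpha,\theta}\psi)_j=\psi_{j+1}+\psi_{j-1}+V(\theta+j\alpha)\psi_j,\qquad \theta\in\T^d,
\]
act on $\ell^2(\Z)$ and have a common spectrum $\Sigma_V$. This paper is about the way in which the smoothness of $V$ controls the gaps of $\Sigma_V$.

We write $|m|=\max_i|m_i|$ and $\|x\|_\T=\dist(x,\Z)$. For $\gamma>0$ and $\tau\ge d$, the set $\DC$ consists of those $\alpha$ with
\[
\|\ip m\alpha\|_\T\ge\gamma|m|^{-\tau}\qquad\text{for all } m\in\Z^d\setminus\{0\}.
\]
The index $k>0$ is real. When it is not an integer, $C^k$ is the H\"older space. The $C^k$ norm is $\|\cdot\|_k$.

\subsection{Spectral gaps}
Let $\cN_V$ be the integrated density of states. By gap labelling \cite{JM,DF}, on each component of $\R\setminus\Sigma_V$ we have $1-\cN_V\equiv\ip m\alpha\pmod 1$ for a unique $m\in\Z^d$. For $m\ne0$, let $G_m(V)$ be the open gap with label $m$, which may be empty. Let $G_0(V)$ be the union of the two unbounded components.

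For Hill operators, gap lengths decay like the Fourier coefficients of the potential \cite{MO}. For small analytic quasi-periodic potentials and Diophantine frequencies, Hadj Amor \cite{Am} proved subexponential decay. Exponential decay is due to Damanik and Goldstein \cite{DG} in the continuum and to Leguil, You, Zhao and Zhou \cite{LYZZ} on the lattice.

In finite regularity, Cai and Wang \cite{CW} proved $|G_m(V)|\le\varepsilon^{1/4}|m|^{-k/9}$ when $\|V\|_k\le\varepsilon$, for small $\varepsilon$ and $k\ge D_0\tau$ with a large constant $D_0$. The best result known to us is that of Cai, Gao and He \cite{CGH}. They obtain the exponent $k-34\tau$ for integers $k>182\tau+2$. For $k>361\tau$ and any $\delta>0$, they also construct potentials with $|G_m|\ge|m|^{-(1+\delta)k-6\tau}$ for infinitely many $m$.

We remove the loss in the exponent altogether, and lower the regularity to $k>2\tau$. Let $\cE_N(V)$ be the $C^0$ distance from $V$ to the real trigonometric polynomials with frequencies in $\{|l|\le N\}$.

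\begin{theorem}\label{main}
Let $\alpha\in\DC$ and $k>2\tau$. There are $\varepsilon_0,C>0$, depending only on $\gamma,\tau,k,d$, such that if $\|V\|_k\le\varepsilon_0$, then
\begin{equation}\label{gap}
|G_m(V)|\le C\|V\|_k\,|m|^{-k}\qquad\text{for all } m\ne0.
\end{equation}
More precisely, for every $s\ge1$ there are $L,C_s$, depending only on $\gamma,\tau,k,d,s$, such that
\begin{equation}\label{fine}
|G_m(V)|\le2\,\cE_{|m|/L}(V)+C_s\big(\|V\|_k|m|^{-k}\big)^s .
\end{equation}
\end{theorem}

By \eqref{fine} and Jackson's inequality, if such a $V$ belongs to $C^{k'}$ with $k'>k$, then \eqref{gap} holds with $k'$ in place of $k$, however large $\|V\|_{k'}$ is. If $k$ is an integer, \eqref{fine} gives $|G_m(V)|=o(|m|^{-k})$.

At the other end of the scale no hypothesis is needed.

\begin{theorem}\label{low}
Let $(1,\alpha)$ be rationally independent and let $V$ be continuous. Then for $m\neq0$,
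\[
|G_m(V)|\le2\max\big\{|V(\theta)-V(\theta')|:\ |\theta-\theta'|\le 1/|m|\big\}.
\]
In particular, \eqref{gap} holds for all $V\in C^k$ when $0<k\le1$.
\end{theorem}

\subsection{Homogeneous spectrum}
The following notion of Carleson \cite{Car} underlies the inverse spectral theory of Sodin and Yuditskii \cite{SY}.

\begin{definition}
A compact set $\Sigma\subset\R$ is $\mu$-homogeneous if $|\Sigma\cap(E-r,E+r)|\ge\mu r$ for all $E\in\Sigma$ and $0<r<\diam\Sigma$. It is homogeneous if this holds for some $\mu>0$.
\end{definition}

Homogeneity was proved for small analytic potentials in \cite{DGL,LYZZ}, and for small $C^k$ potentials with $k\ge D_0\tau$ in \cite{CW}. Cai \cite{Cai} proved almost reducibility for $k>14\tau+2$, and purely absolutely continuous spectrum for larger $k$. Special classes of much rougher potentials are treated in \cite{WY}.

\begin{theorem}\label{hom}
Let $\alpha\in\DC$ and $k>2\tau$. If $\|V\|_k\le\varepsilon_1(\gamma,\tau,k,d)$, then $\Sigma_V$ is $\frac12$-homogeneous, and $H_{V,\alpha,\theta}$ has purely absolutely continuous spectrum for every $\theta$.
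\end{theorem}

\subsection{Sharpness}
Neither the exponent $k$ nor the threshold $2\tau$ can be improved.

\begin{theorem}\label{sharp}
Let $\alpha$ be Diophantine and $k>0$.

{\bf(A)} For any positive numbers $\omega_m$ tending to $0$ as $|m|\to\infty$, there are arbitrarily small $V\in C^k$ with $|G_m(V)|\ge\omega_m|m|^{-k}$ for infinitely many $m$. If $k\notin\mathbb N$, there are arbitrarily small $V\ne0$ in $C^k$ with $|G_m(V)|\ge c(k,d)\|V\|_k|m|^{-k}$ for infinitely many $m$.

{\bf(B)} Put $\Lambda=\liminf_{|n|\to\infty}|n|^k\|\ip n\alpha\|_\T^2$. Suppose that $\Lambda=0$, or that $\Lambda<\infty$ and $k\notin\mathbb N$. Then there are arbitrarily small $V\in C^k$ whose spectrum is not homogeneous and which, if $k>1$, satisfy
\[
\sup_{m\ne0}|m|^k|G_m(V)|=\infty .
\]
\end{theorem}

\begin{corollary}\label{ae}
For almost every $\alpha\in\R^d$ and every $k>0$:
\begin{enumerate}
\item $|G_m(V)|=O(|m|^{-k})$ for all small $V\in C^k$ if and only if $k\le1$ or $k>2d$;
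\item $\Sigma_V$ is homogeneous for all small $V\in C^k$ if and only if $k>2d$.
\end{enumerate}
Moreover, for every $\tau>d$ there are $\gamma>0$ and $\alpha\in\DC$ to which Theorem \ref{sharp}(B) applies for all $k<2\tau$, and also for $k=2\tau$ if $2\tau\notin\mathbb N$.
\end{corollary}

\begin{remark}\rm
For the class $\DC$, the one case that we do not decide is $k=2\tau\in\mathbb N$. We also do not determine the best decay exponent in the range where \eqref{gap} fails.
\end{remark}

\subsection{Structure of the paper}
Section 2 collects standard facts. Section 3 proves almost reducibility for $k>2\tau$. The KAM step uses known devices: resonances are removed by rotations \cite{MP,Eli}, all non-resonant modes are eliminated at once \cite{HY,CCYZ}, and the small divisors are summed in $\ell^2$ \cite{Rus}. The threshold comes from keeping the constant part a rotation at every step. This is done with the diagonal rescaling familiar from proofs of H\"older continuity \cite{AJ,CCYZ}. An error $\eta$ then costs a conjugacy of squared norm about $\eta^{-1}$. At scale $N$ we need $\eta\ll N^{-\tau}$ and $\eta^{-1}N^{-k}\ll\eta$, which is possible when $k>2\tau$.

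Section 4 proves the gap estimates. Unlike \cite{CW,CGH}, we do not reduce the cocycle at a gap edge or use the Moser--P\"oschel argument. We truncate $V$ at degree $|m|/L$ and show that the $m$-th gap of the truncation is negligible. Section 5 proves Theorem \ref{hom}, by a refinement of the gap counting in \cite{DGL,LYZZ,CW}. Section 6 proves Theorem \ref{sharp}. As in \cite{CGH}, the examples are lacunary sums. Their terms are built by the two-scale expansion of homogenization theory \cite{BLP}.

\section{Preliminaries}
We write $F^\pm(\theta)=F(\theta\pm\alpha)$. Matrices carry the operator norm, and $\|\cdot\|_0$ is the supremum norm. For $F=\sum_{l\in\frac12\Z^d}\widehat F(l)e^{2\pi i\ip l\theta}$, $h\ge0$ and $p\in\{1,2\}$, put
\[
|F|_{p,h}=\Big(\sum_l\|\widehat F(l)\|_{\rm HS}^p\,e^{ph|l|}\Big)^{1/p},\qquad \Gamma_h(B)=|B|_{1,h}\,|B^{-1}|_{1,h},
\]
where HS denotes the Hilbert--Schmidt norm. Then $\|F\|_0\le|F|_{1,h}$. By Young's inequality, $|FG|_{p,h}$ and $|GF|_{p,h}$ are at most $|F|_{1,h}|G|_{p,h}$.

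\subsection{Cocycles and the rotation number}
The Schr\"odinger cocycle over $\theta\mapsto\theta+\alpha$ is
\[
S_E^V(\theta)=\begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix}.
\]
A \emph{conjugacy} is a continuous map $B:\R^d\to{\rm GL}^+(2,\R)$ with $B(\theta+l)=\pm B(\theta)$ for $l\in\Z^d$. It takes a cocycle $\cA$ to $\cA^B=(B^+)^{-1}\cA B$, and it preserves $\int\log\det\cA$. Let $R_\varphi$ be the rotation by the angle $2\pi\varphi$. We set $\deg B=n$ if $B$ is homotopic, through conjugacies, to $R_{\ip n\theta/2}$. Degrees add under products.

We use the following standard facts \cite{Jo,JM,DF}.
\begin{itemize}
\item $E\notin\Sigma_V$ if and only if $S_E^V$ is uniformly hyperbolic.
\item The fibered rotation number satisfies $\cN_V(E)=1-2\rho(S^V_E)$ and $2\rho(\cA)\equiv2\rho(\cA^B)+\ip{\deg B}\alpha\pmod 1$.
\item Consequently, for $E\in G_m(V)$, the stable and unstable directions make $m_i$ half-turns as $\theta_i$ increases by $1$.
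\end{itemize}

\begin{lemma}\label{basic}
Let $B$ be a conjugacy and $\cA=(S^V_E)^B$.

{\bf(A)} If $|b_1|>|b_2|$ and $\|\cA-\diag(b_1,b_2)\|_0\le\frac14(|b_1|-|b_2|)$, then $E\in G_{\deg B}(V)$.

{\bf(B)} If $\|\cA-R_\varphi\|_0\le\eta$ with $0<\eta\le1$, then the Lyapunov exponent at $E$ is at most $\eta$, and
\[
\|\cN_V(E)+2\varphi+\ip{\deg B}\alpha\|_\T\le C\eta,\qquad \dist(E,\Sigma_V)\le C\eta,
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
In (A), $\cA$ maps the cone $\{|y|\le|x|\}$ strictly into itself. So $S_E^V$ is uniformly hyperbolic and $2\rho(\cA)\equiv0$.

In (B), $\cA$ turns every vector by $2\pi\varphi+O(\eta)$, which gives the bound on $\cN_V$. The $j$-step transfer matrices have norm $O(e^{\eta|j|})$, which bounds the Lyapunov exponent. Let $\psi\ne0$ solve $H\psi=E\psi$, and put $\phi_j=e^{-2\eta|j|}\psi_j$. Then $\phi\in\ell^2$ and $\|(H-E)\phi\|\le2(e^{2\eta}-1)\|\phi\|$.
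\end{proof}

\subsection{Integrated density of states}
The set $\Sigma_V$ is the support of $d\cN_V$. If $r=\|V-W\|_0$, the min-max principle gives $\cN_V(E-r)\le\cN_W(E)\le\cN_V(E+r)$. Hence
\begin{equation}\label{lip}
\big|\,|G_m(V)|-|G_m(W)|\,\big|\le2\|V-W\|_0\qquad(m\ne0).
\end{equation}

\subsection{Polynomial approximation}
For each real $N>0$ fix a real trigonometric polynomial $V_N$ of degree at most $N$ with $\|V-V_N\|_0=\cE_N(V)$. Jackson's inequality states that
\begin{equation}\label{jack}
\|V\|_0\le\varepsilon,\qquad \cE_N(V)\le\varepsilon N^{-k}\quad\text{for all }N>0,
\end{equation}
whenever $\varepsilon\ge C(k,d)\|V\|_k$.

\section{Dynamical estimates for $k>2\tau$}
In Sections 3--5, apart from the proof of Theorem \ref{low}, we assume $\alpha\in\DC$ and $k>2\tau$. Unless stated otherwise, constants depend only on $\gamma,\tau,k,d$.

\subsection{The analytic KAM step}
The point of the first lemma is that the perturbation has to beat only the first power of the smallest divisor.

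\begin{lemma}\label{kam}
There are $c_0,C>0$ with the following property. Let $K\ge1$, $h>0$ and $0\le h'\le\min\{h/2,1/K\}$, and assume that
\[
t:=(1+h^{-d/2})e^{-hK/4}\le1 .
\]
Let $\cA=R_\rho+F:\T^d\to{\rm GL}^+(2,\R)$ satisfy $\int\log\det\cA=0$ and $|F|_{2,h}\le\eta\le c_0K^{-\tau}$. Then there is a conjugacy $Z$ with $|\deg Z|\le K$ and $\Gamma_{h'}(Z)\le C$ such that
\[
\cA^Z=A+T,\qquad A\in\SL,\qquad\dist(A,\SO)\le C\eta,\qquad|T|_{1,h'}\le C\eta t .
\]
\end{lemma}

\begin{proof}
Use a unitary basis in which $R_\varphi=\diag(e^{2\pi i\varphi},e^{-2\pi i\varphi})$, and index matrix entries by $\sigma,\sigma'\in\{1,-1\}$. The operator $\cL Y=Y^+R_\rho-R_\rho Y$ multiplies $\widehat Y_{\sigma\sigma'}(l)$ by a number of modulus at least $4D(l,\sigma,\sigma')$, where
\[
D(l,\sigma,\sigma')=\|\ip l\alpha-(\sigma-\sigma')\rho\|_\T .
\]
Put $\delta=\gamma(2K)^{-\tau}$. Let $\Pi$ be the projection onto the modes $(l,\sigma,\sigma')$ with $|l|\le K$ and $D\ge\delta/2$. This set is invariant under changing all three signs, so $\Pi$ preserves real matrix functions.

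The points $\ip l\alpha$ with $|l|\le K$ are $\delta$-separated modulo $1$. So for each entry, the sum of $D^{-2}$ over these modes is at most $2\sum_{j\ge0}((j+\frac12)\delta)^{-2}=\pi^2\delta^{-2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{russ}
|\cL^{-1}\Pi X|_{1,h}\le2\delta^{-1}|X|_{2,h}.
\end{equation}

We look for $Y=\cL^{-1}\Pi X$ and $G=(1-\Pi)X$ with $(R_\rho+F)(I+Y)=(I+Y^+)(R_\rho+G)$. This is the fixed point equation
\[
X=F+FY-Y^+G .
\]
Choose $c_0$ so that $\eta\le\delta/12$. On the ball $|X|_{2,h}\le2\eta$ of real matrix functions, \eqref{russ} gives $|Y|_{1,h}\le4\eta/\delta\le\frac13$. The right side therefore maps this ball into itself, with Lipschitz constant at most $10\eta/\delta<1$. We obtain a solution with $|Y|_{1,h}\le\frac13$ and $|G|_{2,h}\le2\eta$.

Write $G=G'+G''$, where $G'$ contains the modes with $|l|\le K$. By separation, the diagonal entries of $G'$ are constant. Its $(1,-1)$ entry contains at most one frequency $n$, and its $(-1,1)$ entry then contains only $-n$. If there is no such frequency, put $n=0$. Conjugation by $R_{\ip n\theta/2}$ turns $R_\rho+G'$ into a constant $A'=R_{\rho-\ip n\alpha/2}+O(\eta)$.

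Let $Z=(I+Y)R_{\ip n\theta/2}$. Since $h'|n|\le1$, we have $\Gamma_{h'}(Z)\le C$, and $\cA^Z=A'+T'$ with
\[
|T'|_{1,h'}\le C|G''|_{1,h/2}\le C\eta\Big(\sum_{|l|>K}e^{-h|l|}\Big)^{1/2}\le C\eta t .
\]
Finally, $\int\log\det(A'+T')=0$, so $\det A'=1+O(\eta t)$ if $c_0$ is small. Take $A=A'/\sqrt{\det A'}$ and $T=T'+A'-A$.
\end{proof}

The second lemma moves a constant matrix closer to the rotations, unless it is visibly hyperbolic.

\begin{lemma}\label{const}
Let $A\in\SL$, $\dist(A,\SO)\le\eta$ and $0<\eta'\le\eta$. There is $P\in\SL$ with $\|P\|^2\le2\eta/\eta'$ such that one of the following holds:
\begin{enumerate}
\item[(i)] $\dist(P^{-1}AP,\SO)\le2\eta'$;
\item[(ii)] $P^{-1}AP=\diag(b_1,b_2)$ with $|b_1|-|b_2|>2\eta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu(A)$ be the norm of the traceless symmetric part of $A$. The singular values of $A$ are $\sqrt{1+\nu^2}\pm\nu$, so $\nu(A)\le\dist(A,\SO)\le2\nu(A)$. After conjugating by a rotation, we may assume
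\[
A=\begin{pmatrix}z&x\\y&z\end{pmatrix},\qquad|x|\ge|y|,\qquad|x+y|=2\nu(A)\le2\eta .
\]
Conjugation by $\diag(p^{1/2},p^{-1/2})$ replaces $(x,y)$ by $(x/p,py)$.

Suppose $xy\le0$. For $p\ge1$ we have $|x|/p-p|y|\le2\eta/p$. Take the least $p\ge1$ with $|x|/p-p|y|\le\eta'$. Then $p\le2\eta/\eta'$ and $|x/p+py|\le\eta'$, so (i) holds.

Suppose $xy>0$, so that $|x|\le2\eta$. If $\sqrt{xy}\le\eta'$, take $p=\max\{1,|x|/\eta'\}$. Both new entries have modulus at most $\eta'$, and (i) holds. If $\sqrt{xy}>\eta'$, take $p=|x|/\sqrt{xy}$. The new matrix is symmetric, with eigenvalues $z\pm\sqrt{xy}$ of equal sign. A further rotation gives (ii).
\end{proof}

\subsection{Quantitative almost reducibility}
Since $k>2\tau$, we can fix $a$ and $\kappa$, depending only on $\tau$ and $k$, with
\begin{equation}\label{par}
\frac\tau k<a<\frac12,\qquad0<\kappa<\min\Big\{\frac{1-2a}3,\ a-\frac\tau k\Big\}.
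\end{equation}

\begin{proposition}\label{ar}
There is $\varepsilon_*>0$ with the following property. Let $V$ satisfy \eqref{jack} with $0<\varepsilon\le\varepsilon_*$. For $N\ge1$ put
\[
\xi=\varepsilon N^{-k},\qquad h=\kappa N^{-1}\log(1/\xi).
\]
Let $U$ be $V$ or $V_N$, and suppose that $E\notin G_m(U)$ for all $|m|\le N$, including $m=0$. Then there are a conjugacy $B$ and $\rho\in\R$ such that $(S_E^{V_N})^B=R_\rho+F$ and
\begin{equation}\label{concl}
|\deg B|\le N,\qquad\Gamma_h(B)\le\xi^{-a-\kappa},\qquad|F|_{2,h}\le\xi^a,\qquad\|F\|_0\le\xi^a .
\end{equation}
\end{proposition}

\begin{proof}
All estimates below hold for small $\varepsilon_*$, uniformly in $N$, $E$ and $j$. Let $J\ge0$ be the largest integer with $\xi^{(1+\kappa)^{-J}}\le\varepsilon$. Put $\xi_j=\xi^{(1+\kappa)^{j-J}}$ for $-1\le j\le J$. Thus
\[
\xi_{j+1}=\xi_j^{1+\kappa},\qquad\xi_J=\xi,\qquad\xi_0\le\varepsilon<\xi_{-1}\le\varepsilon^{1/(1+\kappa)}.
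\]
For $j\ge0$ let $N_j=(\varepsilon/\xi_j)^{1/k}$, $h_j=\kappa N_j^{-1}\log(1/\xi_j)$ and $U_j=V_{N_j}$. Let $U_{-1}=0$. By \eqref{jack},
\[
\|U-U_j\|_0\le2\xi_j,\qquad\|U_{j+1}-U_j\|_0\le2\xi_j .
\]
We construct $B_j$, for $0\le j\le J$, satisfying the conclusion with $(N_j,\xi_j,h_j,U_j)$ in place of $(N,\xi,h,V_N)$. The passage from $j$ to $j+1$, which starts at $j=-1$, has two parts.

\smallskip
\emph{Elimination.} We first find a conjugacy $B'$ with $|\deg B'|\le N_{j+1}$, and a number $\eta\ge\xi_{j+1}^a$, such that $(S_E^{U_j})^{B'}=A+T$ with $A\in\SL$ and
\begin{equation}\label{mid}
\dist(A,\SO)\le\eta,\qquad\eta\,\Gamma_{h_{j+1}}(B')\le C\xi_j^{-\kappa},\qquad\eta\,|T|_{1,h_{j+1}}\le C\xi_j^2 .
\end{equation}
For $j=-1$, note that $|E|\le3$ because $E\notin G_0(U)$. Take $B'=I$, $A=S_E^0$, $T=0$ and $\eta=5$.

For $j\ge0$, let $K=\sqrt{N_jN_{j+1}}=N_j\xi_j^{-\kappa/(2k)}$. Since $h_j^{-1}\le N_j\le\xi_j^{-1/k}$, we have
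\begin{gather*}
\xi_j^aK^\tau\le\xi_j^{\kappa/2}\le c_0,\qquad N_j+K\le N_{j+1},\qquad h_{j+1}\le\min\{h_j/2,1/K\},\\
(1+h_j^{-d/2})e^{-h_jK/4}\le2\xi_j^{-1+\kappa K/(4N_j)}\le\xi_j^2 .
\end{gather*}
So Lemma \ref{kam} applies to $(S_E^{U_j})^{B_j}$ with $h=h_j$ and $h'=h_{j+1}$. It gives \eqref{mid} with $B'=B_jZ$ and $\eta=C\xi_j^a$.

\smallskip
\emph{Rescaling.} Apply Lemma \ref{const} to $A$ with $\eta'=\xi_{j+1}^a/10$, and put $B_{j+1}=B'P$. By \eqref{mid},
\[
\Gamma_{h_{j+1}}(B_{j+1})\le C\xi_j^{-\kappa}\xi_{j+1}^{-a}\le\xi_{j+1}^{-a-\kappa},\qquad|P^{-1}TP|_{1,h_{j+1}}\le C\xi_{j+1}^{1-a}.
\]
Replacing $U_j$ by $U$ or by $U_{j+1}$ changes the conjugated cocycle by at most $2\xi_j\xi_{j+1}^{-a-\kappa}$ in $\|\cdot\|_0$. Since $e^{h_{j+1}N_{j+1}}=\xi_{j+1}^{-\kappa}$, Parseval's identity shows that for $U_{j+1}$ the change in $|\cdot|_{2,h_{j+1}}$ is at most
\[
2\xi_j\,\xi_{j+1}^{-\kappa}\,\xi_{j+1}^{-a-\kappa}\le2\xi_{j+1}^{1-a-3\kappa}.
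\]
By \eqref{par}, these changes and $P^{-1}TP$ are all smaller than $\eta'/10$.

In case (ii) of Lemma \ref{const}, Lemma \ref{basic}(A) would give $E\in G_m(U)$ with $|m|=|\deg B_{j+1}|\le N$. This is excluded. So (i) holds, and \eqref{concl} follows at step $j+1$.
\end{proof}

\section{Gap estimates}
\subsection{The optimal upper bound}
The strip in Proposition \ref{ar} has width of order $N^{-1}\log(1/\xi)$. One more KAM step, with cutoff a large multiple of $N$, therefore gains any prescribed power of $\xi$.

\begin{proof}[Proof of Theorem \ref{main}]
Estimate \eqref{gap} follows from \eqref{fine} with $s=1$ and \eqref{jack}, so we prove \eqref{fine}. We may assume $V\ne0$. Let $\varepsilon=C(k,d)\|V\|_k\le\varepsilon_*$, and put
\[
L=16(s+1)/\kappa,\qquad N=|m|/L,\qquad\xi=\varepsilon N^{-k}.
\]
By \eqref{lip}, it suffices to show that
\begin{equation}\label{trunc}
|G_m(V_N)|\le C_s\,\xi^s .
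\end{equation}
If $N<1$, then $V_N$ is constant and has no bounded gaps. Also $|G_m(V_N)|\le2\|V_N\|_0\le4\varepsilon_*$ by \eqref{lip}. So we may assume that $N\ge1$ and that $\xi$ is smaller than a constant depending on $s$.

Let $E\in G_m(V_N)$. As $|m|>N$, Proposition \ref{ar} applies with $U=V_N$. Take $K=|m|/2=LN/2$. Since $h^{-1}\le N\le\xi^{-1/k}$,
\[
\xi^aK^\tau\le L^\tau\xi^{a-\tau/k}\le c_0,\qquad(1+h^{-d/2})e^{-hK/4}\le2\xi^{-1+\kappa L/8}\le\xi^{2s}.
\]
Lemma \ref{kam} with $h'=0$ now gives a conjugacy $B'$, with $|\deg B'|\le N+K<|m|$, such that
\[
(S_E^{V_N})^{B'}=A+T,\qquad\dist(A,\SO)\le C\xi^a,\qquad\|T\|_0\le C\xi^{a+2s}.
\]
Apply Lemma \ref{const} with $\eta'=\xi^s$. Then $\|P^{-1}TP\|_0\le C\xi^{2a+s}\le\xi^s/2$.

In case (ii), Lemma \ref{basic}(A) would place $E$ in the gap with label $\deg B'\ne m$, which is impossible. So $(S_E^{V_N})^{B'P}$ is within $3\xi^s$ of a rotation. Lemma \ref{basic}(B) gives $\dist(E,\Sigma_{V_N})\le C\xi^s$. Taking $E$ to be the midpoint of the gap proves \eqref{trunc}.
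\end{proof}

\subsection{The range $k\le1$}
We use the classical description of the label as a winding number of Dirichlet eigenvalues; see for example \cite{KP}.

\begin{proof}[Proof of Theorem \ref{low}]
Let $\omega$ be the maximum in the statement, and suppose $|G_m(V)|>2\omega$. Let $E_*$ be the midpoint of the gap. Choose $i$ with $|m_i|=|m|$, and restrict the phase to the line $\theta=te_i$, $t\in\R$.

For $E\in G_m(V)$, let $\psi$ be the solution that decays at $+\infty$. Let $\varphi(t,E)\in\R$ be a continuous choice of the angle of the line through $(\psi_1,\psi_0)$. Then $\varphi(t,E)\in\pi\Z$ exactly when $E$ is an eigenvalue of the restriction $H_t^+$ of $H_{V,\alpha,\theta}$ to $\{1,2,\dots\}$.

The spectrum of $H_t^+$ in $G_m(V)$ is discrete, and it contains at most one point. Indeed, each such eigenvalue is a zero of $\ip{\delta_0}{(H_{V,\alpha,\theta}-E)^{-1}\delta_0}$, which is strictly increasing in $E$ on the gap.

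The function $\varphi(\cdot,E_*)$ changes by $\pm\pi|m|$ over a period. So there are $t_0<t_1\le t_0+1/|m|$ at which it takes two different values in $\pi\Z$. For $t\in[t_0,t_1]$ we have $\|H_t^+-H_{t_0}^+\|\le\omega$. Hence $H_t^+$ has an eigenvalue $E(t)\in[E_*-\omega,E_*+\omega]\subset G_m(V)$. By uniqueness, $E(t)$ is continuous and $E(t_0)=E(t_1)=E_*$. Then $\varphi(t,E(t))$ is continuous with values in $\pi\Z$, hence constant. This contradicts the choice of $t_0$ and $t_1$.
\end{proof}

\section{Homogeneous spectrum}
\begin{proof}[Proof of Theorem \ref{hom}]
For small $\|V\|_k$, \eqref{jack} holds with $\varepsilon=\varepsilon_*$. Let $E\in\Sigma_V$ and $0<r\le\varepsilon_*$. Apply Proposition \ref{ar} with $U=V$ and with $N$ chosen so that $\xi=r$. For $|E'-E|\le r$,
\[
\|(S^V_{E'})^B-R_\rho\|_0\le r^a+2r^{1-a-\kappa}\le3r^a .
\]
By Lemma \ref{basic}(B), the Lyapunov exponent vanishes on $\Sigma_V$, and
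\begin{equation}\label{hold}
\|\cN_V(E')-\cN_V(E)\|_\T\le Cr^a\qquad(|E'-E|\le r).
\end{equation}
After enlarging $C$, this holds for all $r>0$.

Let $r\le1$ and $I=(E-r,E+r)$. Let $\mathcal M\subset\Z^d$ be the set of labels of the gaps that meet $I$. We may assume it is nonempty, and we choose $m_0\in\mathcal M$ of least norm. Since $\diam\Sigma_V>2$, at most one unbounded component meets $I$. As $E\in\Sigma_V$, it follows that $|G_{m_0}(V)\cap I|\le r$.

By \eqref{hold}, the points $\ip m\alpha$ with $m\in\mathcal M$ lie in an arc of length $Cr^a$. The Diophantine condition then has two consequences. First, every $m\in\mathcal M\setminus\{m_0\}$ satisfies $|m|\ge|m-m_0|/2\ge R:=cr^{-a/\tau}$. Second, at most $1+Cr^a(2^{j+2}R)^\tau\le C2^{j\tau}$ elements of $\mathcal M$ have $|m|\le2^{j+1}R$. By \eqref{gap} and \eqref{par},
\[
\sum_{m\in\mathcal M\setminus\{m_0\}}|G_m(V)|\le C\|V\|_k\sum_{j\ge0}2^{j\tau}(2^jR)^{-k}\le C\|V\|_k\,r^{ak/\tau}\le C\|V\|_k\,r .
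\]
Hence $|\Sigma_V\cap I|\ge(1-C\|V\|_k)r$.

For $1<r<\diam\Sigma_V$, the interval $I$ meets the convex hull of $\Sigma_V$ in length at least $r$. The bounded gaps have total length at most $C\|V\|_k$, since $k>d$. So the same inequality holds, and $\Sigma_V$ is $\frac12$-homogeneous for small $V$.

The last assertion follows from three known results. By Kotani's theorem \cite{DF}, for almost every $\theta$ the operator $H_{V,\alpha,\theta}$ is reflectionless on the set where the Lyapunov exponent vanishes, which here is $\Sigma_V$. Being reflectionless on a given set is preserved under bounded pointwise limits of potentials \cite{Rem}, so this holds for every $\theta$. Finally, a Jacobi matrix whose spectrum is homogeneous, and which is reflectionless on it, has purely absolutely continuous spectrum \cite{SY,GZ,PR}.
\end{proof}

\section{Sharpness}
In this section $\alpha$ is Diophantine, $k>0$, and $[f]$ denotes the mean of $f$. The equation $\chi^+-\chi=f-[f]$ has a smooth solution for every smooth $f$.

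We use vectors $n\in\Z^d$ with $\ip n\alpha\equiv\delta\pmod 1$, where $\delta=\|\ip n\alpha\|_\T$, and we write $x=\ip n\theta$. The shift of $\theta$ by $\alpha$ moves $x$ by $\delta$ modulo $1$. The symbols $O$ and $o$ refer to $\delta\to0$, with all earlier choices fixed.

If $\nu>0$ and $b>\liminf|n|^\nu\|\ip n\alpha\|_\T$, then there are arbitrarily large $n$ with
\begin{equation}\label{select}
2^{-1-\nu}b\le|n|^\nu\delta\le b .
\end{equation}
Indeed, take a large $n_0$ with $b_0:=|n_0|^\nu\|\ip{n_0}\alpha\|_\T\le b$. Let $l$ be the largest integer with $l^{1+\nu}b_0\le b$, and put $n=\pm ln_0$.

\subsection{Potentials with a ground state}
For a smooth positive function $u$ on $\T^d$, put
\[
V_u=2-\frac{u^++u^-}u,\qquad g=uu^+,\qquad\zeta=\zeta(u)=[u^2]\,[1/g].
\]
By the Cauchy--Schwarz inequality, $\zeta\ge1$. Neither $V_u$ nor $\zeta$ changes when $u$ is multiplied by a constant, so we normalize $[u^2]=1$. With $\Delta f=g(f^+-f)-g^-(f-f^-)$, we have
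\begin{equation}\label{gs}
(uf)^++(uf)^-+(V_u-2)uf=u^{-1}\Delta f .
\end{equation}
Summation by parts gives $H_{V_u,\alpha,\theta}\le2$, and $u$ provides a bounded solution at energy $2$. Hence $\max\Sigma_{V_u}=2$.

\begin{lemma}\label{plant}
Fix $u$ and a smooth positive function $w$ on $\T$. For small $\delta$ there is a smooth positive function $\tilde u=u(\theta)(w(x)+O(\delta))$ such that
\[
V_{\tilde u}=V_u-\frac{\delta^2}\zeta\,q,\qquad q=\frac{w''(x)}{w(x)}+\delta\,e(\theta,x),
\]
where $e$ is $O(1)$ in every $C^l(\T^{d+1})$. If instead $w=1+\beta w_1$, with $w_1$ fixed and $\beta\to0$, then $e$ is $O(\beta)$ in every $C^l(\T^{d+1})$.
\end{lemma}

\begin{proof}
Choose smooth functions $\chi_1,z,\chi_2$ on $\T^d$, in this order, such that
\[
1+\chi_1^+-\chi_1=\frac1{\zeta g},\qquad z-z^-=\frac{u^2-1}\zeta,\qquad\frac12+\chi_1^++\chi_2^+-\chi_2=\frac zg .
\]
The free constant in $z$ is chosen so that the third equation is solvable. Put
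\[
f=w(x)+\delta\chi_1(\theta)w'(x)+\delta^2\chi_2(\theta)w''(x).
\]
Taylor's formula in $x$ gives $g(f^+-f)=\delta\zeta^{-1}w'+\delta^2zw''+O(\delta^3)$, and hence
\[
\Delta f=\delta^2(\zeta^{-1}+z-z^-)w''+O(\delta^3)=\delta^2\zeta^{-1}u^2w''+O(\delta^3).
\]
The remainders are estimated in every $C^l(\T^{d+1})$, and they are linear in $w'$ and its derivatives. Take $\tilde u=uf$. By \eqref{gs}, $V_{\tilde u}=V_u-\Delta f/(u^2f)$, which proves the lemma.
\end{proof}

Consider the eigenvalue equation for the potential $V_u-\delta^2q/\zeta$ at the energy $E=2-\delta^2\lambda/\zeta$. Write $\psi_j=u_j\phi_j$ and $p_j=\zeta g_{j-1}(\phi_j-\phi_{j-1})/\delta$, where $u_j,g_j$ are the values at $\theta+j\alpha$. By \eqref{gs}, the pair $(\phi_j,p_j)$ evolves under the cocycle
\begin{equation}\label{resc}
\cA=\begin{pmatrix}1&\delta/(\zeta g)\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\delta(q-\lambda)u^2&1\end{pmatrix}.
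\end{equation}
This change of variables is triangular, hence homotopic to a constant. So Lemma \ref{basic}(A) applies to $\cA$, up to the sign of the label. An overall sign of a conjugated cocycle plays no role in that lemma, and we omit it.

We shall use the following \emph{averaging in $\theta$}. Suppose a cocycle equals $I+\epsilon(\Xi(\theta,x)+o(1))$, where $\Xi$ is smooth on $\T^{d+1}$ and $\epsilon\to0$. Let $\bar\Xi(x)$ be the mean of $\Xi$ in $\theta$, and solve $Y(\theta+\alpha,x)-Y(\theta,x)=\Xi-\bar\Xi$. Conjugation by $I+\epsilon Y$ then gives $I+\epsilon(\bar\Xi(x)+o(1))$.

\subsection{Two perturbations}
Given $\sigma>0$, both perturbations will satisfy
\begin{equation}\label{cost}
\|V_{\tilde u}-V_u\|_l\le C\sigma|n|^{l-k},\qquad l=0,1,\dots,\lfloor k\rfloor+1 .
\end{equation}
From now on $C$ and $c$ depend only on $k$ and $d$, and in particular not on $u$.

\begin{lemma}\label{small}
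Given $u$ and $\sigma$, there are arbitrarily large $n$, and functions $\tilde u$ satisfying \eqref{cost}, such that one of the gaps $G_{\pm n}(V_{\tilde u})$ has length at least $\frac12\sigma|n|^{-k}$.
\end{lemma}

\begin{proof}
Let $\nu=\min\{1/2,k/4\}$. By Dirichlet's theorem and \eqref{select}, we can take $\delta\asymp|n|^{-\nu}$. Put $\beta=\sigma\zeta|n|^{-k}\delta^{-2}$. Then $\beta\to0$, and $\beta\ge\delta^p$ for some fixed integer $p$. Apply Lemma \ref{plant} with $w=1-\beta(2\pi)^{-2}\cos2\pi x$. We get $q=\beta(\cos2\pi x+o(1))$ in every $C^l(\T^{d+1})$, which gives \eqref{cost}.

Let $\cA^0_\lambda$ be the cocycle \eqref{resc} with $q=0$, for $\lambda$ near $\pi^2$. Its logarithm is a power series in $\delta$ whose coefficients are smooth and traceless. The leading coefficient has mean $D_\lambda=\left(\begin{smallmatrix}0&1\\-\lambda&0\end{smallmatrix}\right)$.

Conjugation by $\exp(\delta^iY_i(\theta))$ subtracts $Y_i^+-Y_i$ from the $i$-th coefficient and leaves the earlier ones unchanged. Doing this for $i=1,\dots,p+1$, we conjugate $\cA_\lambda^0$ by a map $I+O(\delta)$ to
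\[
\exp(\delta D_{\lambda,\delta})+O(\delta^{p+2}).
\]
Here $D_{\lambda,\delta}=D_\lambda+O(\delta)$ is traceless, independent of $\theta$, and continuous in $\lambda$. Choose $\lambda_*=\pi^2+O(\delta)$ with $\det D_{\lambda_*,\delta}=\pi^2$. Then $D_{\lambda_*,\delta}$ is conjugate to $D_{\pi^2}$ by a matrix $I+O(\delta)$. Let
\[
\Phi(x)=\exp(xD_{\pi^2})=\begin{pmatrix}\cos\pi x&\pi^{-1}\sin\pi x\\-\pi\sin\pi x&\cos\pi x\end{pmatrix}.
\]
We have found a conjugacy $Z=(I+O(\delta))\Phi(x)$, of degree $\pm n$, that takes $\cA^0_{\lambda_*}$ to $I+O(\delta^{p+2})=I+o(\delta\beta)$.

Now restore $q$, and take $\lambda=\lambda_*+s\beta$ with $|s|\le\frac14$. Uniformly in $s$,
\[
\cA^Z=I+\delta\beta\big(u^2X_s(x)+o(1)\big),\qquad X_s(x)=(\cos2\pi x-s)\,\Phi(x)^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}\Phi(x).
\]
Averaging in $\theta$ removes the factor $u^2$. Next conjugate by $I+\beta Y(x)$, where $Y$ is periodic and $Y'=X_s-[X_s]$. The result is $I+\delta\beta([X_s]+o(1))$, where
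\[
[X_s]=\frac14\begin{pmatrix}0&\pi^{-2}(1+2s)\\1-2s&0\end{pmatrix}.
\]
This matrix has real nonzero eigenvalues for $|s|\le\frac14$. Diagonalize it and apply Lemma \ref{basic}(A). For large $n$, the corresponding energies all lie in a gap with label $\pm n$. They fill an interval of length $\beta\delta^2/(2\zeta)=\frac12\sigma|n|^{-k}$.
\end{proof}

The second perturbation reproduces, at the top of the spectrum, a Hill operator with deep wells. We use standard Floquet theory \cite{Ea}, and we include a proof of the classical estimate that we need.

\begin{lemma}\label{hill}
For large $M$, the spectrum of $-\partial_x^2+M\cos2\pi x$ on $\R$ starts below $-M/2$, and it meets $(-\infty,0]$ in a set of measure at most $C$. Moreover, for some $j\ge c\sqrt M$, the $j$-th gap has length at least $c\sqrt M$.
\end{lemma}

\begin{proof}
Let $\lambda_j(t)$, $j\ge1$, be the eigenvalues for the boundary condition $\psi(x+1)=e^{it}\psi(x)$, where $0\le t\le\pi$. The range of $\lambda_j$ is the $j$-th band. Compare with the free operator, and use test functions supported where $\cos2\pi x\le-\frac34$. This gives
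\begin{equation}\label{mm}
\pi^2(j-1)^2-M\le\lambda_j(t)\le Cj^2-\tfrac34M .
\end{equation}
For $0<t<\pi$ and a normalized eigenfunction $\psi$, we have $|\lambda_j'(t)|=2|{\rm Im}\,\bar\psi\psi'|$, and the right side does not depend on $x$.

Fix a nonzero smooth periodic function $\chi\ge0$ supported where $\cos2\pi x\ge\frac12$. If $\lambda_j(t)\le0$, multiplying the equation by $\chi\bar\psi$ and integrating gives
\[
\sqrt{2M}\int_0^1\chi|\psi||\psi'|\le\int_0^1\chi\Big(|\psi'|^2+\frac M2|\psi|^2\Big)\le\frac12\int_0^1\chi''|\psi|^2\le C .
\]
So each band meets $(-\infty,0]$ in length at most $CM^{-1/2}$. By \eqref{mm}, the first band lies below $-M/2$, and at most $C\sqrt M$ bands meet $(-\infty,0]$. This proves the first assertion.

It follows that $[-M/2,0]$ is covered, up to measure $C$, by at most $C\sqrt M$ gaps. By \eqref{mm}, each of them has index at least $c\sqrt M$. Take the longest.
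\end{proof}

\begin{lemma}\label{large}
Let $u$ and $\sigma,M>0$ satisfy $\Lambda<\sigma\zeta(u)/M$. There are arbitrarily large $n$, and functions $\tilde u$ satisfying \eqref{cost}, such that $\zeta(\tilde u)\ge(1+c_M)\zeta(u)$. Here $c_M>0$ depends only on $M$. If $M$ is large, then in addition there are $0<r\le\sigma|n|^{-k}$ and $m\ne0$ with
\[
|\Sigma_{V_{\tilde u}}\cap[2-r,2]|\le\frac{Cr}M,\qquad|m|^k|G_m(V_{\tilde u})|\ge c\,\sigma M^{(k-1)/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{select} with $\nu=k/2$, we can take
\begin{equation}\label{tune}
2^{-2-k}\sigma\le M|n|^k\delta^2/\zeta\le\sigma .
\end{equation}
Let $w$ be the positive periodic ground state of $-\partial_x^2+M\cos2\pi x$, with eigenvalue $\lambda_0\in[-M,0]$. Then $Q:=w''/w=M\cos2\pi x-\lambda_0$. Take $\tilde u$ from Lemma \ref{plant}. Since $\|Q\|_l\le CM$ for $l\le\lfloor k\rfloor+1$, \eqref{cost} holds for large $n$. By the Riemann--Lebesgue lemma,
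\[
\zeta(\tilde u)/\zeta(u)\to[w^2][w^{-2}],
\]
and the limit exceeds $1$ because $w$ is not constant.

Averaging in $\theta$ conjugates \eqref{resc} to
\[
I+\delta\big(D(x)+o(1)\big),\qquad D(x)=\begin{pmatrix}0&1\\Q(x)-\lambda&0\end{pmatrix}.
\]
Let $\lambda$ lie in the $j$-th gap of $-\partial_x^2+Q$. Floquet theory gives $\ell>0$ and a smooth map $\Phi:\R\to\SL$ with
\[
\Phi(x+1)=(-1)^j\Phi(x),\qquad\Phi'=D\Phi-\Phi\diag(\ell,-\ell).
\]
The columns of $\Phi$ make $j$ half-turns per period. Conjugation by $\Phi(x)$ has degree $\pm jn$ and yields $I+\delta(\diag(\ell,-\ell)+o(1))$. By Lemma \ref{basic}(A), the energy $2-\delta^2\lambda/\zeta$ lies in a gap of $V_{\tilde u}$ with label $\pm jn$ once $n$ is large. This is uniform for $\lambda$ in compact subsets of the $j$-th gap.

Now let $M$ be large. By Lemma \ref{hill}, finitely many compact intervals contained in gaps of $-\partial_x^2+Q$ fill $[0,M/2]$ up to measure $C$. This gives the first estimate, with $r=M\delta^2/(2\zeta)$. The long gap in Lemma \ref{hill} gives a label $m$ with
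\[
|m|\ge c\sqrt M\,|n|,\qquad|G_m(V_{\tilde u})|\ge c\sqrt M\,\delta^2/\zeta .
\]
Together with \eqref{tune}, this gives the second estimate.
\end{proof}

\subsection{Construction of the examples}
\begin{proof}[Proof of Theorem \ref{sharp}]
Start from $u_0=1$, so that $V_{u_0}=0$. Obtain $u_i$ from $u_{i-1}$ by Lemma \ref{small} or Lemma \ref{large}, with parameters $\sigma_i$ and $n_i$ such that $|n_{i+1}|\ge2|n_i|$. Let $V=\lim V_{u_i}$.

By \eqref{cost} and interpolation, $\|V\|_k\le C\sum_i\sigma_i$. If $k\notin\mathbb N$, we even have $\|V\|_k\le C\sup_i\sigma_i$. Indeed, with $l=\lfloor k\rfloor$, the increments over a distance $t$ of the derivatives of order $l$ are bounded by
\[
C\sum_i\sigma_i\min\{|n_i|^{l-k},\,t|n_i|^{l+1-k}\}\le C\,t^{k-l}\sup_i\sigma_i .
\]

Each $n_i$ may be taken as large as we please. So we can make $\|V-V_{u_i}\|_0$ smaller than any number determined by the first $i$ steps. The spectrum of $V$ lies in the $\|V-V_{u_i}\|_0$-neighbourhood of $\Sigma_{V_{u_i}}$, and \eqref{lip} controls the gaps. We can therefore arrange that the spectral estimates obtained at each step hold for $V$, up to a factor $2$. Also $\max\Sigma_V=\lim\max\Sigma_{V_{u_i}}=2$. Fix a small $\sigma>0$.

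(A) Use Lemma \ref{small} with $\sigma_i=2^{-i}\sigma$, and take $n_i$ so large that $\omega_{\pm n_i}\le\sigma_i/4$. For the second assertion use $\sigma_i=\sigma$.

(B) If $\Lambda=0$, then Lemma \ref{large} applies with any parameters. Use $\sigma_i=2^{-i}\sigma$ and $M_i\to\infty$. When $k>1$, let $M_i$ grow so fast that $\sigma_iM_i^{(k-1)/2}\to\infty$. Then
\[
|\Sigma_V\cap(2-r_i,2+r_i)|\le Cr_i/M_i,\qquad r_i\to0,
\]
so $\Sigma_V$ is not homogeneous. When $k>1$, the numbers $|m|^k|G_m(V)|$ are unbounded.

If $\Lambda<\infty$ and $k\notin\mathbb N$, use $\sigma_i=\sigma$ at every step. Fix $M_0>0$ with $\Lambda<\sigma/M_0$. Since $\zeta\ge1$, Lemma \ref{large} always applies with $M=M_0$, and it multiplies $\zeta$ by at least $1+c_{M_0}$. After finitely many such steps, it applies with any prescribed $M$. So we can use it with arbitrarily large $M$ along a subsequence of steps, and we conclude as before.
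\end{proof}

\begin{proof}[Proof of Corollary \ref{ae}]
Almost every $\alpha$ is Diophantine with every exponent $\tau>d$. By the Khintchine--Groshev theorem, almost every $\alpha$ also satisfies $\liminf|n|^d\|\ip n\alpha\|_\T=0$, so that $\Lambda=0$ for $k\le2d$. Now (1) and (2) follow from Theorems \ref{main}, \ref{low}, \ref{hom} and \ref{sharp}.

Given $\tau>d$, choose $\alpha_1$ whose continued fraction denominators satisfy $q_{i+1}\asymp q_i^\tau$. By the Borel--Cantelli lemma, almost every choice of the other coordinates gives $\alpha\in\DC$ for some $\gamma$. For this $\alpha$ we have $\liminf|n|^\tau\|\ip n\alpha\|_\T<\infty$. Hence $\Lambda=0$ for $k<2\tau$, and $\Lambda<\infty$ for $k=2\tau$.
\end{proof}

\end{document}
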